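# Almost sure growth in the α-dynamo: the exact long-wavelength rate for randomly stirred fluids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the growth rate of long-wavelength magnetic fields in individual realizations of a helical random flow, without any closure approximation. For spatially periodic mixing flows with no small-scale dynamo and an exact α-coefficient $\alpha\ne0$, we prove that a mode of wavenumber $k$ grows almost surely at the rate $|\alpha|k+o(k)$. This holds for all small $k$ outside an exponentially small set. We apply it to the Navier–Stokes equation with a white-in-time helical force. In three dimensions, with an ultraviolet cutoff, the dynamo persists at arbitrarily small magnetic Reynolds number, for all fluid viscosities outside a discrete set. For flows uniform along the rotation axis no cutoff is needed, the fluid viscosity is arbitrary, and the dynamo operates at every magnetic viscosity outside a discrete set. Arbitrarily weak helicity suffices in both cases.

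## I. Introduction

Planets, stars and galaxies keep their magnetic fields in spite of ohmic losses. The usual explanation of the large-scale part of these fields is the α-effect: helical motions produce a mean electromotive force along the mean field, which then grows at a rate proportional to its wavenumber [1]. The motions are random, and the coefficient α is defined by an average. An astrophysical body, however, experiences only one realization. Ensemble averages of a multiplicative process can be dominated by rare realizations, so growth on average does not imply growth in a typical one.

Basu [2] studied the α-effect of a fluid stirred by a Gaussian helical force. He calculated α in the lowest order of a diagrammatic expansion, for general force correlations, fluid viscosity $\nu$ and magnetic viscosity $\mu$. From a one-loop renormalization group he argued that regular spectra give growth at any $\mu$, whereas Kolmogorov (K41) spectra require an Ekman number $M\lesssim1/2$. Dittrich *et al.* [3] derived mean-field equations for renovating flows, and Boldyrev, Cattaneo and Rosner [4] treated the second moment for helical flows that are δ-correlated in time. Yushkov, Illarionov and Sokoloff [5] studied typical realizations of a mean-field model in which a random α is prescribed. Seshasayanan and Alexakis [6] simulated turbulent flows that are uniform along one axis. They observed the growth rate $|\alpha|k$ over a wide range of Reynolds numbers.

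Proofs have concerned prescribed flows. Roberts [7] established the α-effect for periodic flows that are steady or periodic in time, and used analyticity in $\mu$ to extend it to almost all resistivities. Coti Zelati, Sorella and Villringer made α-instability the basis of a fast dynamo in $\mathbb R^3$ [8], and later constructed a smooth steady fast dynamo on the torus [9]. Rowan [10] proved almost sure fast growth for a specially designed sequence of random shears. None of these results covers a velocity generated by the randomly forced Navier–Stokes equation.

We therefore ask:

1. Does α give the growth rate of a typical realization in the hydrodynamic limit $k\to0$?
2. Can α be shown to be nonzero beyond perturbation theory in the Reynolds numbers?
3. Is there a threshold in magnetic Reynolds number or in helicity?

The main difficulty is that a Gaussian force produces arbitrarily strong bursts. One burst can turn the growing mode into a decaying one, so the invariant cones used in the perturbation theory of Lyapunov exponents [11] are not available. We instead use subharmonicity in complex $k$, a tool due to Herman and to Craig and Simon [12]. The new step is to calculate the growth up to time $t$ at a wavenumber of order $1/t$, where bursts are harmless. A boundary Harnack inequality then transfers this information to wavenumbers independent of $t$.

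Let $\Lambda(k)$ be the almost sure growth rate at wavenumber $k$. Our principal results are as follows.

- **Growth law.** For every flow satisfying conditions (A)–(D) of Sec. II, $\Lambda(k)\le|\alpha|k+Ck^{5/4}$ for all small $k>0$. If $\alpha\neq0$, then $\Lambda(k)\ge|\alpha|k-k^{6/5}>0$ for all small $k$ outside a set whose measure in $(0,r)$ is at most $C\exp(-cr^{-1/20})$.
- **Three dimensions.** Take the Navier–Stokes equation with any ultraviolet cutoff and any nondegenerate isotropic force whose helicity spectrum satisfies $\sum_q\tilde D/q^2\ne0$. For all $\nu$ outside a discrete set and all $\mu\ge\mu_0(\nu)$, the conditions hold and $\alpha\ne0$.
- **Axially uniform flows.** Take the Navier–Stokes equation without cutoff, with a force independent of $z$ as in Sec. III B. The conditions hold for **all** $\nu,\mu>0$. For each $\nu$ and each energy spectrum of the force, and for every helicity spectrum outside one hyperplane, $\alpha\ne0$ for all $\mu$ outside a discrete set.

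The discrete sets can accumulate only at zero viscosity. In Sec. II we define the exact α. In Sec. III we verify the conditions and evaluate α for the two stirred fluids. The growth law is proved in Sec. IV, and Sec. V contains our conclusions.

## II. Dynamo growth: the exact α-coefficient

The velocity $u$ is real, solenoidal and $2\pi$-periodic, with zero spatial average. It is a stationary process, continuous in time with values in $C^1$. It has three components and depends either on $d=3$ coordinates or on the $d=2$ coordinates $x,y$.

We write $\langle\cdot\rangle$ for the spatial average and $\mathbb E$ for the ensemble average. For fields, $|b|$ is the root mean square norm and $|b|_\infty$ the maximum norm. Operator norms are $\|\cdot\|$, and $\|X\|_p=(\mathbb E|X|^p)^{1/p}$. Constants $c,C>0$ may depend on $\mu$ and on the law of $u$, unless stated otherwise.

In the kinematic regime the magnetic field obeys $\partial_tB=\nabla\times(u\times B)+\mu\nabla^2B$. Put $B=b\,e^{ik\,n\cdot x}$, where $b$ is periodic in the same $d$ coordinates as $u$. Here $n$ is a unit vector, with $n=\hat z$ if $d=2$. Then

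$$\partial_tb=Lb+kVb-\mu k^2b,\tag{1}$$

$$Lb=\nabla\times(u\times b)+\mu\nabla^2b,\qquad Vb=\Gamma(u\times b)+2i\mu\,n\cdot\nabla b,\qquad \Gamma=i\,n\times{}.$$

The matrix Γ is Hermitian, with eigenvalues $\pm1,0$.

Let $U_k(t,s)$ be the propagator of Eq. (1) on $H=L^2(\mathbb T^d;\mathbb C^3)$. It is holomorphic in $k$ and preserves the subspace $\Sigma_k$ on which $(\nabla+ikn)\cdot b=0$. The energy identity gives

$$\frac d{dt}|b|^2+\mu|\nabla b|^2\le\mu^{-1}|u|_\infty^2|b|^2\qquad(k=0),\tag{2}$$

$$\log^+\|U_k(t,s)\|\le C\int_s^t(1+|u|_\infty^2)\,dt'\qquad(|k|\le1).\tag{3}$$

At $k=0$ the average $Pb=\langle b\rangle$ is conserved. Let $H_0$ be the subspace on which it vanishes. We impose three conditions now and a fourth below.

**(A) Moments.** All moments of $u_*=\sup_{0\le t\le1}|u(t)|_{C^1}$ are finite.

**(B) No small-scale dynamo.** For some $c_0>0$,

$$K=\sup_{0\le s\le1,\ t\ge s}e^{c_0(t-s)}\big\|U_0(t,s)|_{H_0}\big\|$$

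satisfies $\mathbb EK^{500}<\infty$. We have not optimized the exponent.

**(C) Mixing.** There is $c_1\in(0,1)$ with the following property. For each $T\ge1$ one can construct a copy $\tilde u$ of $u$, independent of $\{u(s):s\le0\}$, such that

$$\mathbb E|u(s)-\tilde u(s)|_{C^1}\le Ce^{-c_1T}\qquad\text{for }(1-c_1)T\le s\le T.$$

By (C), bounded Lipschitz functions of finitely many values of $u$ decorrelate, so $u$ is ergodic. The subadditive ergodic theorem and Eq. (3) then show that

$$\Lambda(k)=\lim_{t\to\infty}t^{-1}\log\big\|U_k(t,0)|_{\Sigma_k}\big\|\tag{4}$$

exists almost surely and is not random.

This rate does not depend on the initial field correlations. The propagators are compact, so when $\Lambda>-\infty$ Ruelle's multiplicative ergodic theorem [13] shows that all seeds outside a proper closed subspace of $\Sigma_k$ grow at the rate Λ. A Gaussian seed that is independent of $u$ and has positive variance in every mode avoids this subspace with probability one.

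The stationary response to a uniform field $e$ is

$$G(t)e=e+\int_{-\infty}^tU_0(t,s)\,(e\cdot\nabla)u(s)\,ds.\tag{5}$$

It solves $\partial_tb=Lb$ with $\langle b\rangle=e$. By (A), (B) and Hölder's inequality, $\sup_{0\le t\le1}\|G(t)\|$ has a finite moment of order 400. The electromotive force defines a random matrix

$$\mathcal A(t)e=\langle u\times G(t)e\rangle .\tag{6}$$

Its mean is the α-tensor of mean-field theory [1], with no expansion made.

**(D) Isotropy.** There is a real number α such that $\Gamma\,\mathbb E\mathcal A=\alpha\Gamma$.

We shall need the following bound on the fluctuations of $\mathcal A$:

$$\mathbb E\Big\|\int_0^N(\mathcal A-\mathbb E\mathcal A)\,dt\Big\|^2\le CN.\tag{7}$$

To prove it, let $\tilde G$ and $\tilde{\mathcal A}$ belong to the copy in (C), and put $T_0=(1-c_1)T$. The difference $\delta=(G-\tilde G)e$ lies in $H_0$ and satisfies

$$\delta(T)=U_0(T,T_0)\delta(T_0)+\int_{T_0}^TU_0(T,s)\,\nabla\times\big[(u-\tilde u)\times\tilde Ge\big]\,ds .$$

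By (B), the first term is exponentially small in $T$ in the norm $\|\cdot\|_4$. In the second, every moment of $|u-\tilde u|_{C^1}$ is exponentially small, by interpolation between (A) and (C). Equation (2) bounds $\int|\nabla\tilde Ge|^2ds$ over each unit interval by $C(1+\tilde u_*^2)\sup\|\tilde G\|^2$. Hölder's inequality on unit intervals therefore gives $\|\delta(T)\|_4\le Ce^{-cT}$.

Hence $\|\mathcal A(T)-\tilde{\mathcal A}(T)\|_2\le Ce^{-cT}$. Since $\tilde{\mathcal A}(T)$ is independent of $\mathcal A(0)$, the covariance of $\mathcal A$ decays exponentially, and Eq. (7) follows.

## III. Formulation for a randomly stirred fluid

The velocity now solves

$$\partial_tu+u\cdot\nabla u=-\nabla p+\nu\nabla^2u+f,\qquad\nabla\cdot u=0 .\tag{8}$$

We use the Gaussian force of Ref. [2], written in terms of helical modes with $iq\times h_\pm=\pm|q|h_\pm$. Its amplitudes are independent, apart from the reality condition, and

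$$\mathbb E\,f_\pm(q,t)\overline{f_\pm(q,t')}=2\,(D\pm|q|\tilde D)\,\delta(t-t').\tag{9}$$

The energy spectrum $D$ and the helicity spectrum $\tilde D$ are functions of $|q|$, with $|q\tilde D|\le D$. Only finitely many wavevectors $q\ne0$ are forced.

### A. The α in three dimensions: dependence on the force correlations and the viscosity

We project Eq. (8) onto the modes $0<|q|\le q_*$ and assume $|q\tilde D|<D$ on all of them. The cutoff $q_*$ is arbitrary. The K41 choice $D\propto|q|^{-3}$, $\tilde D\propto|q|^{-4}$ is included.

The projected equation is a finite-dimensional diffusion with nondegenerate noise, and its nonlinearity conserves energy. Itô's formula for $|u|^2$ and the exponential supermartingale inequality give, for all small $\kappa>0$ and initial value $u_0$,

$$\mathbb E_{u_0}e^{\kappa|u(1)|^2}\le Ce^{\kappa e^{-\nu}|u_0|^2},\qquad \mathbb E_{u_0}e^{\kappa\nu\int_0^T|u|^2dt}\le e^{\kappa|u_0|^2+CT}.\tag{10}$$

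By Harris's theorem [14] there is a unique stationary law π, and $e^{\kappa|u|^2}$ is π-integrable. The transition operators converge exponentially to π in operator norm on the space $X$ of functions with $\sup|F(u)|e^{-\kappa|u|^2}<\infty$. Condition (A) follows from the same energy estimate.

*Condition (C).* Given the history up to time 0, couple $u(T/2)$ maximally to a variable $\tilde u(T/2)$ of law π. Sample the earlier history of $\tilde u$ from the stationary process conditioned on this value. After time $T/2$, drive $u$ and $\tilde u$ by the same force. Then $\tilde u$ has the required independence, and $u=\tilde u$ on $[T/2,T]$ except on an event of exponentially small probability.

*Condition (B).* On $H_0$, Eq. (2) gives

$$\big\|U_0(t,s)|_{H_0}\big\|\le\exp\Big[-\frac\mu2(t-s)+\frac1{2\mu}\int_s^t|u|_\infty^2dt'\Big].$$

Take $c_0=1$ and bound the supremum defining $K^{500}$ by a sum over $t\in[m,m+1]$. Since $|u|_\infty\le C|u|$, Eq. (10) bounds $\mathbb EK^{500}$ by a geometric series, uniformly for all sufficiently large $\mu$.

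*Condition (D).* By uniqueness, π is invariant under the rotations of the cube. The matrix $\mathbb E\mathcal A$ commutes with them and is therefore a multiple of the identity.

We next evaluate α. For a stationary field $b$ define

$$\mathcal Sb(t)=\int_0^\infty e^{\mu\tau\nabla^2}\nabla\times(u\times b)(t-\tau)\,d\tau .$$

Since $\|e^{\tau\nabla^2}\nabla\times\|\le C\tau^{-1/2}e^{-\tau/2}$, we have $\|\mathcal Sb\|_p\le C\mu^{-1}\|b\|_{2p}$ with $C$ independent of $\mu$. Iterating $Ge=e+\mathcal SGe$ in Eq. (6) and taking the trace gives

$$\alpha=-\frac13\int_0^\infty\mathbb E\big\langle u(0)\cdot\nabla\times e^{\mu\tau\nabla^2}u(-\tau)\big\rangle\,d\tau+O(\mu^{-2}).\tag{11}$$

Rescaling τ by $\mu$, we obtain

$$\lim_{\mu\to\infty}\mu\alpha=-\tfrac13I(\nu),\qquad I(\nu)=\mathbb E\big\langle u\cdot(-\nabla^2)^{-1}\nabla\times u\big\rangle.\tag{12}$$

If $u\cdot\nabla u$ is dropped from Eq. (8), all the above still holds and $u$ is Gaussian. The next term of the iteration is then cubic in $u$ and averages to zero, so

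$$\alpha=-\frac23\sum_q\frac{\tilde D}{\nu(\nu+\mu)q^2}+O(\mu^{-3}).$$

Up to conventions of sign and normalization, this is the tree-level formula of Ref. [2], now with a bound on its error.

For the nonlinear equation it remains to show that $I(\nu)\ne0$. Itô's formula gives $\mathbb E|u|^4=O(\nu^{-2})$ as $\nu\to\infty$. Applied to $\langle u\cdot(\nabla^2)^{-2}\nabla\times u\rangle$, it gives

$$\nu I(\nu)=2\sum_q\tilde D/q^2+O(\nu^{-3/2}).\tag{13}$$

Moreover, $I$ is real analytic on $(0,\infty)$. By Girsanov's theorem, the time-one transition operator at viscosity $\nu+\zeta$ is

$$F\mapsto\mathbb E_{u_0}\big[F(u(1))\,e^{\zeta Z-\zeta^2[Z]/2}\big].$$

The expectation is taken at viscosity $\nu$, and $Z$ is the value at time one of a martingale with quadratic variation $[Z]\le C\int_0^1|u|^2dt$. For small complex ζ, Hölder's inequality and Eq. (10) bound this expression by

$$C\|F\|_X\exp\big[(\kappa e^{-\nu}+C|\zeta|^2)|u_0|^2\big].$$

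The operators thus form a bounded holomorphic family on $X$. At $\zeta=0$ the eigenvalue 1 is simple and isolated, so the corresponding spectral projection is holomorphic in ζ [15]. For real ζ this projection is the stationary average, which proves the claim.

If $\sum_q\tilde D/q^2\ne0$, Eq. (13) now shows that the zeros of $I$ are isolated and bounded above. At any other $\nu$, Eq. (12) gives $\alpha\ne0$ for all large $\mu$. This proves the second principal result.

### B. The α for axially uniform flows: arbitrary viscosities

We now remove the cutoff and force only wavevectors with $q_z=0$. We assume that they generate $\mathbb Z^2$ and do not all have the same length. Write $u=v+w\hat z$ with $v$ horizontal, and put $a^\perp=\hat z\times a$. Let $\omega=\nabla^\perp\cdot v$ and $\psi=(-\nabla^2)^{-1}\omega$, so that $v^\perp=\nabla\psi$. Equation (8) becomes

$$\partial_t\omega+v\cdot\nabla\omega=\nu\nabla^2\omega+g,\qquad\partial_tw+v\cdot\nabla w=\nu\nabla^2w+f_z.\tag{14}$$

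A Coriolis force $2\Omega\hat z\times u=2\Omega\nabla\psi$ is a gradient, so these are exact solutions at any rotation rate. By Eq. (9), $g(q)$ has strength $2q^2D$, and

$$f_z(q)=(\tilde D/D)\,g(q)+f'(q),\tag{15}$$

with $f'$ independent of $g$.

We use two known facts about the vorticity equation.

- It has a unique stationary law π. For small κ, the Wasserstein-1 distance in $L^2$ between π and the law at time $t$ started from $\omega_0$ is at most $Ce^{\kappa|\omega_0|^2-ct}$ (Hairer and Mattingly [16], Theorems 1.4 and 3.4).
- For the stationary solution, the supremum of every Sobolev norm over a unit time interval has all moments. Also $\mathbb Ee^{\kappa|\omega|^2}<\infty$ and $\mathbb E\exp(\kappa\int_0^T|\omega|^2dt)\le Ce^{CT}$ for small κ [17].

*Condition (A).* Write $w=w_0+\theta$, where $w_0$ is the stationary solution of $\partial_tw_0=\nu\nabla^2w_0+f_z$. Then θ is a passive scalar with source $-v\cdot\nabla w_0$. Energy estimates and interpolation give

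$$\frac d{dt}|\theta|^2\le-\nu|\theta|^2+C|v\cdot\nabla w_0|^2,$$

$$\frac d{dt}|\theta|_{H^m}^2\le-\nu|\theta|_{H^m}^2+C(1+|v|_{C^m})^{m+1}|\theta|^2+C|v\cdot\nabla w_0|_{H^m}^2 .$$

Integrating from the distant past yields a unique stationary $w$, with the same moment properties as $v$.

*Condition (B).* The following is a quantitative form of Zeldovich's antidynamo argument [18]. For $b=b_h+\beta\hat z$, Eq. (1) at $k=0$ reads

$$\partial_tb_h=-\nabla^\perp(v^\perp\cdot b_h)+\mu\nabla^2b_h,\qquad\partial_t\beta+v\cdot\nabla\beta=\mu\nabla^2\beta+\nabla\cdot(wb_h).\tag{16}$$

On $H_0$ write $b_h=\nabla^\perp a+\nabla\phi$, with $\langle a\rangle=0$. Then ϕ solves the heat equation, and $a$ is a passive scalar whose source is the mean-free part of $-v^\perp\cdot\nabla\phi$. Using $|\nabla a|^2\le|a||\nabla^2a|$ in the third line, we find

$$\begin{aligned}
\tfrac d{dt}|\nabla\phi|^2&\le-2\mu|\nabla\phi|^2,\\
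\tfrac d{dt}|a|^2&\le-\mu|a|^2+C|v|_\infty^2|\nabla\phi|^2,\\
\tfrac d{dt}|\nabla a|^2&\le-\tfrac\mu2|\nabla a|^2+C|v|_\infty^4|a|^2+C|v|_\infty^2|\nabla\phi|^2,\\
\tfrac d{dt}|\beta|^2&\le-\mu|\beta|^2+C|w|_\infty^2\big(|\nabla a|^2+|\nabla\phi|^2\big).
\end{aligned}$$

Each quantity is driven only by those above it. Hence

$$|b(t)|^2\le Ce^{-\mu(t-s)/2}\Big[1+\int_s^t(1+|u|_\infty^4)\,dt'\Big]^3|b(s)|^2 .$$

With $c_0=\mu/8$, all moments of $K$ are finite, for every $\mu>0$.

*Condition (C).* Put $T_1=(1-\epsilon)T$. Construct $\tilde u$ as in Sec. III A, but couple the vorticities at time $T_1$ using the Wasserstein bound. Then $\mathbb E|\omega(T_1)-\tilde\omega(T_1)|\le Ce^{-cT_1}$.

On $[T_1,T]$ the forces agree. The two-dimensional uniqueness estimate for $\delta v=v-\tilde v$ is

$$|\delta v(s)|\le|\delta v(T_1)|\exp\Big(C\int_{T_1}^s|\omega|^2dt\Big).$$

For a small fixed $\eta>0$, the Cauchy–Schwarz inequality gives $\mathbb E|\delta v(s)|^\eta\le Ce^{-c\eta T_1+C\epsilon T}$. Choose ε so that the exponent is negative. By interpolation, all moments of $|\delta v(s)|$ are then exponentially small.

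For $\delta w=w-\tilde w$ we have

$$\tfrac d{dt}|\delta w|^2\le-\nu|\delta w|^2+\nu^{-1}|\tilde w|_\infty^2|\delta v|^2 .$$

So $\delta w$ is also exponentially small for $(1-\epsilon/2)T\le s\le T$. Interpolation with higher Sobolev norms gives (C).

*Condition (D).* The law of $u$ is invariant under a quarter turn about $\hat z$ and a half turn about $\hat x$. The horizontal block of $\mathbb E\mathcal A$ is therefore a multiple α of the identity. Also $G\hat z=\hat z$, so $\mathcal A\hat z=0$. Since $\Gamma\hat z=0$, condition (D) follows.

We now evaluate α. For a horizontal unit vector $e$, Eq. (16) gives $Ge=e+\nabla^\perp\chi+\beta\hat z$, where

$$\begin{aligned}
\partial_t\chi+v\cdot\nabla\chi&=\mu\nabla^2\chi-e\cdot\nabla\psi,\\
\partial_t\beta+v\cdot\nabla\beta&=\mu\nabla^2\beta+e\cdot\nabla w-\nabla\cdot(\chi\nabla^\perp w).
\end{aligned}\tag{17}$$

Equation (6) becomes

$$\alpha=\mathbb E\big\langle\chi\,e\cdot\nabla w-\beta\,e\cdot\nabla\psi\big\rangle .\tag{18}$$

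Following Roberts [7], we let $\mu$ be complex, with $\mu'=\operatorname{Re}\mu>0$. Advection by the real field $v$ still drops out of the energy identities, so

$$\tfrac d{dt}|\chi|\le-\mu'|\chi|+|v|,\qquad\tfrac d{dt}|\beta|^2\le-\mu'|\beta|^2+\frac C{\mu'}|\nabla w|_\infty^2(1+|\chi|^2),$$

with $C$ independent of $\mu$. The solutions of Eq. (17) started from zero at time $-T$ are holomorphic in $\mu$. By these estimates they converge as $T\to\infty$, locally uniformly in $\mu$ and in every moment. Thus α is holomorphic in the half-plane $\operatorname{Re}\mu>0$.

For real $\mu\to\infty$, the same estimates give $\|\chi\|_p,\|\beta\|_p=O(\mu^{-1})$. Write Eq. (17) in Duhamel form with the heat kernel. The advective terms and the last term are divergences of quantities of order $\mu^{-1}$, so they contribute $O(\mu^{-2})$. Consequently, in mean square,

$$\mu\chi\to-(-\nabla^2)^{-1}e\cdot\nabla\psi,\qquad\mu\beta\to(-\nabla^2)^{-1}e\cdot\nabla w .$$

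Averaging Eq. (18) over $e=\hat x,\hat y$ gives

$$\lim_{\mu\to\infty}\mu\alpha=-\mathbb E\langle w\psi\rangle.\tag{19}$$

Whenever the right side is nonzero, the positive zeros of $\alpha(\mu)$ are isolated and bounded above.

It remains to decide when $\mathbb E\langle w\psi\rangle\ne0$. The part of $w$ driven by $f'$ has zero mean given $g$. By Eq. (15), both $\mathbb E\langle w\psi\rangle$ and α are therefore *linear* in $\tilde D$, for fixed $D$ and $\nu$.

Suppose $\tilde D=\lambda D$ with $\lambda\ne0$. The two equations (14) have the same form, so the part of $w$ driven by $g$ is exactly $\lambda\omega$. Hence, at every Reynolds number,

$$\mathbb E\langle w\psi\rangle=\lambda\,\mathbb E|v|^2\ne0.\tag{20}$$

The linear functional is thus nonzero and vanishes only on a hyperplane of helicity spectra. This proves the third principal result.

There is also an explicit sufficient condition that does not involve $\nu$. For general $\tilde D$, write the part of $w$ driven by $g$ as $\lambda\omega+\vartheta$. The Itô balances are

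$$\nu\,\mathbb E|\omega|^2=\sum_qD,\qquad\nu\,\mathbb E|\nabla\omega|^2=\sum_qq^2D,\qquad\nu\,\mathbb E|\nabla\vartheta|^2=\sum_qq^2\frac{(\tilde D-\lambda D)^2}D.$$

We also have $(\mathbb E|\omega|^2)^2\le\mathbb E|v|^2\,\mathbb E|\nabla\omega|^2$ and $(\mathbb E\langle\vartheta\psi\rangle)^2\le\mathbb E|\nabla\vartheta|^2\,\mathbb E|v|^2$. It follows that $\mathbb E\langle w\psi\rangle\ne0$ for every $\nu$ if, for some λ,

$$\lambda^2\Big(\sum_qD\Big)^2>\Big(\sum_qq^2D\Big)\sum_qq^2\frac{(\tilde D-\lambda D)^2}D .\tag{21}$$

## IV. Hydrodynamic limit of the growth rate

We return to a general flow satisfying (A)–(D) and prove the growth law. In this section $N$ and the final time $t$ are integers.

### A. Propagation over a long interval

Let $|k|\le N^{-3/2}$, with $k$ complex and $N$ larger than a constant $N_0$. Put $Y=N^{1/80}$. Let $\mathcal E_N$ be the event that the translates of $u_*$, $K$ and $\sup_{[0,1]}\|G\|$ to every unit interval of $[0,N]$ are at most $Y$. Markov's inequality gives

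$$\mathbb P(\mathcal E_N^c)\le CNY^{-400}=CN^{-4}.\tag{22}$$

We decompose the propagator at $k=0$ as

$$U_0(s,s')=G(s)P+R(s,s'),\qquad R(s,s')=U_0(s,s')\,[1-G(s')P].$$

The range of $1-GP$ lies in $H_0$. On $\mathcal E_N$, for $0\le s'\le s\le N$, we therefore have

$$\|R(s,s')\|\le2Y^2e^{-c_0(s-s')},\qquad\|U_0(s,s')\|\le3Y^2 .$$

By Eq. (2), every solution of $\partial_tb=Lb$ satisfies $\int_J|Vb|\,ds\le CY\sup_J|b|$ on any interval $J\subset[0,N]$ of length at most one. In particular,

$$\int_{s'}^N|V(s)U_0(s,s')b|\,ds\le CNY^3|b| .$$

Expand $e^{\mu k^2N}U_k(N,0)$ in its Duhamel series in powers of $kV$. Integrating over the latest time first, we bound the term of order $m$ by $3Y^2(CNY^3|k|)^m$. The series converges, and the terms with $m\ge2$ sum to $O(Y^8/N)$.

The first-order term is $k\int_0^NU_0(N,s)V(s)U_0(s,0)\,ds$. Its parts containing $R$ are $O(|k|Y^5)$, because $R$ decays exponentially. Since $PVG=\Gamma\mathcal A$, we obtain on $\mathcal E_N$

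$$U_k(N,0)=G(N)\Big[1+k\Gamma\int_0^N\mathcal A\,ds\Big]P+O(Y^8/N).\tag{23}$$

The factor $e^{-\mu k^2N}=1+O(N^{-2})$ and the term $R(N,0)$ have been absorbed in the error.

Now separate the mean field from the remainder by the stationary change of variables

$$\Theta_sb=\big(Pb,\ b-G(s)Pb\big)\in\mathbb C^3\oplus H_0 .$$

Both $\Theta_s$ and its inverse have norm at most $C\|G(s)\|$. In these variables the error in Eq. (23) is $O(Y^{10}/N)=O(N^{-7/8})$.

By (D) and Eq. (7), replacing $k\Gamma\int\mathcal A\,ds$ by $\alpha kN\Gamma$ costs at most $C|k|N^{1/2}\le C/N$ in expectation. Also $1+\alpha kN\Gamma=e^{\alpha kN\Gamma}+O(1/N)$. With $W=\Theta_NU_k(N,0)\Theta_0^{-1}$, we conclude that

$$\mathbb E\Big[\mathbf 1_{\mathcal E_N}\big\|W-(e^{\alpha kN\Gamma}\oplus0)\big\|\Big]\le CN^{-7/8}.\tag{24}$$

### B. Upper bound for complex wavenumbers

Since Γ is Hermitian, $\|e^{\alpha kN\Gamma}\|=e^{N|\alpha\operatorname{Re}k|}$. Equation (3) gives $\big\|\log^+\|W\|\big\|_2\le CN$. By Eq. (22), the event $\mathcal E_N^c$ therefore contributes at most $C/N$ to the mean of $\log^+\|W\|$. Hence

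$$\mathbb E\log^+\|W\|\le N|\alpha\operatorname{Re}k|+CN^{-7/8}.\tag{25}$$

For $0<|k|\le k_0$, with $k_0$ small, choose $N=\lfloor|k|^{-2/3}\rfloor$. Divide $[0,t]$ into intervals of length $N$ and one shorter interval. Equation (25) applies to each of them, unless the last is shorter than $N_0$, in which case Eq. (3) bounds its contribution by a constant. The intermediate factors Θ cancel in the product, and the two at the ends contribute a constant. Since $N^{-15/8}\le C|k|^{5/4}$,

$$t^{-1}\mathbb E\log^+\|U_k(t,0)\|\le|\alpha\operatorname{Re}k|+C_1|k|^{5/4}+C_1/t.\tag{26}$$

Letting $t\to\infty$ gives $\Lambda(k)\le|\alpha|k+C_1k^{5/4}$ for $0<k\le k_0$.

### C. Lower bound

Assume $\alpha\ne0$, and let $h$ be a constant unit vector with $\Gamma h=\operatorname{sgn}(\alpha)h$. Then $n\cdot h=0$, so $h\in\Sigma_k$ for every $k$. Define

$$\Lambda_t(k)=t^{-1}\mathbb E\log^+|U_k(t,0)h| .$$

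This function is continuous and subharmonic in $k$, because $U_kh$ is holomorphic and Eq. (3) justifies the averaging. The subadditive ergodic theorem also gives convergence in mean, so

$$\limsup_{t\to\infty}\Lambda_t(k)\le\Lambda^+(k):=\max\{\Lambda(k),0\}.\tag{27}$$

*Growth at a wavenumber of order $1/t$.* Fix an integer $\ell\ge1$, and put

$$N=j^2,\qquad k_j=j^{-3},\qquad t_j=\ell j^3 .$$

The interval $[0,t_j]$ consists of $\ell j$ intervals of length $N$. By Eq. (22), the translate of $\mathcal E_N$ occurs on all of them with probability tending to one. By Eq. (24), the sum of their errors has mean at most $C\ell j^{-3/4}$ on that event. The product of the norms of the leading terms is $e^{|\alpha|\ell}$, independently of $j$. Therefore

$$\Theta_{t_j}U_{k_j}(t_j,0)\Theta_0^{-1}\to e^{\alpha\ell\Gamma}\oplus0\quad\text{in probability.}$$

Applying this to $\Theta_0h$ shows that $PU_{k_j}(t_j,0)h\to e^{|\alpha|\ell}h$ in probability. Since $|b|\ge|Pb|$ and $k_jt_j=\ell$, Fatou's lemma gives

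$$\liminf_{j\to\infty}\Lambda_{t_j}(k_j)/k_j\ge|\alpha|.\tag{28}$$

*A nonnegative superharmonic function.* Fix $r\le k_0/2$ and consider the disc $|k-r|<r$, which touches the imaginary axis at the origin. On this disc

$$\Phi(k)=2(2r)^{1/4}\operatorname{Re}k-\operatorname{Re}k^{5/4}$$

is harmonic. For $k=|k|e^{i\sigma}$ with $|\sigma|\le\pi/2$,

$$\Phi(k)\ge|k|^{5/4}\big[\cos\sigma+\sin\sigma\sin(\sigma/4)\big]\ge|k|^{5/4}/5 .$$

By Eq. (26), the function

$$F_j(k)=|\alpha|\operatorname{Re}k+5C_1\Phi(k)+C_1/t_j-\Lambda_{t_j}(k)$$

is nonnegative and superharmonic on the disc. Choose $\ell\ge r^{-1/4}$. Since $\Phi(k_j)\le2(2r)^{1/4}k_j$, Eq. (28) gives, for all large $j$,

$$F_j(k_j)\le C_2r^{1/4}k_j,\tag{29}$$

with $C_2$ independent of $r$.

*Transfer to fixed wavenumbers.* Put $\xi=(k-r)/r$. By the Riesz–Herglotz representation [19], $F_j=\int\mathcal K(\xi,\zeta)\,d\rho(\zeta)$ for a positive measure ρ on the closed unit disc, where

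$$\mathcal K=\frac1{1-|\zeta|}\log\left|\frac{1-\xi\bar\zeta}{\xi-\zeta}\right|\quad(|\zeta|<1),\qquad\mathcal K=\frac{1-|\xi|^2}{|\zeta-\xi|^2}\quad(|\zeta|=1).$$

Use $|1-\xi\bar\zeta|^2-|\xi-\zeta|^2=(1-|\xi|^2)(1-|\zeta|^2)$ together with $1-1/y\le\log y\le y-1$. This gives

- $\mathcal K\ge(1-|\xi|)/8$ everywhere;
- $\mathcal K\le16$ for $|\xi|\le1/2$ and $|\zeta|\ge3/4$.

For $|\zeta|<3/4$ we have directly $\mathcal K\le4\log(2/|\xi-\zeta|)$.

At $k=k_j$ we have $1-|\xi|=k_j/r$. The lower bound on $\mathcal K$ and Eq. (29) then show that the total mass of ρ is at most $8C_2r^{5/4}$. The upper bounds show that $\int_{-1/2}^{1/2}e^{\mathcal K/8}d\xi$ is bounded uniformly in ζ. Jensen's inequality for the normalized measure ρ now gives

$$\int_{r/2}^{3r/2}\exp\Big[\frac{F_j(k)}{64C_2r^{5/4}}\Big]dk\le Cr .$$

On the real axis $F_j\ge|\alpha|k-\Lambda_{t_j}(k)$. Letting $j\to\infty$, and using Eq. (27) and Fatou's lemma, we arrive at

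$$\int_{r/2}^{3r/2}\exp\Big[c\,\frac{|\alpha|k-\Lambda^+(k)}{r^{5/4}}\Big]dk\le Cr,\qquad0<r\le k_0/2.\tag{30}$$

For small $k$ the quantity $|\alpha|k-k^{6/5}$ is positive. At any $k\in[r/2,3r/2]$ where Λ falls below it, the exponent in Eq. (30) is at least $c\,r^{-1/20}$. Such $k$ therefore have measure at most $Cr\exp(-cr^{-1/20})$. Summing over dyadic values of $r$ completes the proof of the growth law.

## V. Conclusions

We have shown that the α-coefficient, although defined by an average, fixes the long-wavelength growth rate of almost every realization. The result holds for unbounded velocities with finite correlation time, and for any independent Gaussian seed field that excites all modes. For the stirred fluids of Sec. III it replaces the tree-level calculation of Ref. [2] by an exact statement. For axially uniform flows it proves, under random forcing, the linear law seen in the simulations of Ref. [6]. When $\alpha\neq0$ for such a flow, the heights $2\pi/k$ of a periodic box for which the dynamo fails form a set of finite Lebesgue measure.

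Neither model has a threshold in magnetic Reynolds number or in helicity. Reference [2] relates the helicity to the Ekman number by $\tilde D=2D/M$. For axially uniform flows this is the case covered by Eq. (20). There α is exactly proportional to $1/M$, and the exceptional values of $\mu$ do not depend on $M$. Growth thus occurs however large $M$ is. In three dimensions the same holds at large $\mu$ for K41 forcing with a finite outer scale, apart from the exceptional values of $\nu$.

Our analysis concerns wavelengths longer than the outer scale of the flow. It does not test the $k^{2/3}$ law or the threshold proposed in Ref. [2] for wavenumbers inside an unlimited inertial range. It is kinematic and does not address saturation. The constants depend on $\mu$, so no fast dynamo is claimed. It remains open whether the exceptional set of wavenumbers is empty, and whether the cutoff and the restriction to large $\mu$ can be removed in three dimensions.
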